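# Uniqueness and non-uniqueness for the degenerate complex Monge–Ampère equation on Hermitian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a compact Kähler manifold, a bounded potential is determined up to a constant by its Monge–Ampère measure. For general Hermitian metrics this was known for $L^p$ densities with a positive lower bound. We show that it holds for all measures on every compact complex surface. We show that it fails on every projective manifold of dimension at least three, even for smooth potentials and smooth densities that are positive almost everywhere. In all dimensions we prove a uniqueness criterion that covers singular Chern–Ricci-flat metrics, and a sharp bound on the dimension of the solution set.

## 1. Introduction

Let $X$ be a compact connected complex manifold of dimension $n$. We put $d^c=\frac i2(\bar\partial-\partial)$. For a smooth real $(1,1)$-form $\theta$, not necessarily closed, write $\theta_u=\theta+dd^cu$. A quasi-plurisubharmonic function $u$ is *$\theta$-psh* if $\theta_u\ge0$.

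Let $\omega$ be a Hermitian metric, and let $0\le f\in L^p$ with $p>1$ and $\int f\omega^n>0$. Kołodziej and Nguyen [KN1] proved that there are a constant $c>0$ and a continuous $\omega$-psh function $u$ with
$$\omega_u^n=cf\,\omega^n. \tag{1}$$
Their theorem left open whether $u$ is unique up to an additive constant. We settle this question.

### Previous results

* For Kähler $\omega$, uniqueness is due to Calabi for smooth solutions, to Błocki [Bł] for bounded solutions, and to Dinew [D2] in the full mass class.
* For Hermitian $\omega$ and smooth $f>0$, smooth solutions exist and are unique (Tosatti–Weinkove [TW]).
* The best general result we know is that of Kołodziej–Nguyen [KN2]: uniqueness holds if $f\in L^p$ and $f\ge c_0>0$. See also Lu–Phung–Tô [LPT].
* For $f\ge0$, the constant $c$ is unique. So is the solution of the different equation $\omega_u^n=e^{\lambda u}f\omega^n$ with $\lambda>0$ (Nguyen [Ng]). Guedj and Lu [GL3] extended these two statements, and existence, to semipositive big forms. For recent existence and regularity results in that setting see [DZZ, BLZ].

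### New results

We call $\theta$ *big* if there are a Hermitian metric $\omega$ and a quasi-psh function $\rho\le0$, with $e^\rho$ continuous, such that
$$\theta+dd^c\rho\ge\omega. \tag{2}$$
Every Hermitian metric is big, with $\rho=0$. So is the pull-back of a Hermitian form under a resolution of singularities [GL3, §1.1].

**Theorem A (uniqueness on surfaces).** *Let $n=2$ and let $\theta$ be big, for instance any Hermitian metric. If $u,v$ are bounded $\theta$-psh functions with $\theta_u^2=\theta_v^2$, then $u-v$ is constant.*

**Theorem B (non-uniqueness for $n\ge3$).** *Every projective manifold of dimension $n\ge3$ carries a Hermitian metric $\omega$ and a smooth function $f\ge0$, positive almost everywhere, such that $\omega_u^n=f\omega^n$ has a continuum of smooth $\omega$-psh solutions, no two of which differ by a constant. On $\mathbb P^n$ one can take $\omega$ and $f$ real-analytic, with $f$ vanishing only on two smooth real hypersurfaces.*

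On $\mathbb P^3$, with $\omega_{FS}=dd^c\log|z|^2$ and $x=(|z_0|^2+|z_1|^2)/|z|^2$, one such equation is
$$\big(\omega_{FS}+48\,dx\wedge d^cx+dd^cu\big)^3=9(1-4x)^2(3-4x)^2\,\omega_{FS}^3. \tag{3}$$

So the lower bound in [KN2] cannot be replaced by "$f>0$ almost everywhere". It can, however, be weakened considerably.

**Theorem C (a criterion in all dimensions).** *Let $\theta$ be big and let $0\le f\in L^p$, $p>1$. Suppose there are a connected open set $G\subset X$ and $g\in W^{1,1}_{\rm loc}(G)$ such that $f\ge e^g$ a.e. on $G$ and $f=0$ a.e. outside $G$. Then any two bounded $\theta$-psh solutions of $\theta_u^n=f\omega^n$ differ by a constant.*

This applies to $L^p$ densities $e^{\psi^+-\psi^-}$ with $\psi^\pm$ quasi-psh, and to continuous $f$ with $\{f>0\}$ connected. Example (3) shows that connectedness cannot be dropped. It also shows that $W^{1,1}$ cannot be replaced by $W^{s,1}$ for any $s<1$, since $\log|t|\in W^{s,1}_{\rm loc}(\mathbb R)$.

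**Corollary.** *Let $V$ be a compact connected variety with log terminal singularities, $\omega_V$ a Hermitian form and $\mu_V$ an adapted measure. The bounded $\omega_V$-psh solution of $(\omega_V+dd^c\varphi)^n=c\mu_V$ is unique up to an additive constant.*

This is the equation that produces the singular Chern–Ricci-flat metrics of [GL3, Theorem E]. The corollary follows from Theorem C on a resolution. There $\mu_V$ has an $L^p$ density that is smooth and positive outside a proper analytic subset.

Our last result bounds the failure of uniqueness. Following [GL2], let $\mathrm{Vol}_-(\omega)$ be the infimum of $\int_X\omega_\varphi^n$ over bounded $\omega$-psh functions $\varphi$.

**Theorem D (size of the solution set).** *Let $\omega$ be Hermitian. Suppose the set $\mathcal S$ of continuous $\omega$-psh solutions of $\omega_u^n=\mu$ is nonempty.*

1. *If $\mathrm{Vol}_-(\omega)>0$, there are points $\xi_1,\dots,\xi_N\in X$, with $N\le\mu(X)/\mathrm{Vol}_-(\omega)$, such that*
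$$\sup_X|u-v|=\max_i|u(\xi_i)-v(\xi_i)|\qquad\text{for all }u,v\in\mathcal S.$$
*If $\mu=f\omega^n$ with $f\in L^p$, $p>1$, the same holds for every $\omega$, with $N\le C(\omega,p)\|f\|_p^p$.*

2. *If $\mu(X)<2\,\mathrm{Vol}_-(\omega)$, bounded solutions are unique up to a constant. This part does not require $\mathcal S\neq\emptyset$. It applies to every $\mu$ when $\omega'\le\omega\le\Lambda\omega'$ with $\omega'$ Kähler and $\Lambda^n<2$.*

3. *The bounds involving $\mathrm{Vol}_-$ are sharp. For $n\ge3$, $N\ge2$ and $\varepsilon>0$, there are real-analytic $\omega,\mu$ on $\mathbb P^n$ with $\mu(X)<(N+\varepsilon)\mathrm{Vol}_-(\omega)$ such that $\mathcal S$ contains a topological $N$-cube.*

We do not decide whether counterexamples exist on every non-projective manifold of dimension at least three.

### Method

The starting point is an idea of Cheng and Xu [CX, §5.3]. They study viscosity solutions of Hessian equations with continuous, strictly positive right-hand side, and reduce uniqueness to strict monotonicity of the solvability constant. Given two solutions $u,v$, they compare $u$ with $(1-r)v+r\eta$ for small $r$. Their observation is that $\eta$ needs to be a strict subsolution only near the set $E$ where $u-v$ is minimal.

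We turn this into an unconditional statement for arbitrary measures (Lemma 1). Roughly, the part of the measure near $E$ dominates an entire Monge–Ampère measure, even if the metric is enlarged arbitrarily away from $E$. We take $\eta$ to be an envelope, as in Guedj and Lu's proof of the domination principle [GL2, GL3].

On a surface, this lemma is incompatible with $u-v$ being nonconstant. In higher dimensions it shows that a counterexample needs two disjoint sets that each carry a full Monge–Ampère mass. Tubes around two skew lines in $\mathbb P^3$ provide such sets.

## 2. Standard facts

Let $\mathcal D$ be the space of differences of bounded quasi-psh functions. An inequality between elements of $\mathcal D$ that holds almost everywhere holds everywhere. Also $\mathcal D\subset W^{1,2}$.

**(F1) Bedford–Taylor calculus** [BT1, BT2, GZ]. For $\varphi_i\in\mathcal D$, the products
$$dd^c\varphi_1\wedge\dots\wedge dd^c\varphi_k,\qquad d\varphi_0\wedge d^c\varphi_0\wedge dd^c\varphi_1\wedge\dots\wedge dd^c\varphi_k$$
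are currents of order zero that do not charge pluripolar sets. Products involving smooth forms are defined by multilinearity. A product of positive currents $\theta_i+dd^c\varphi_i$, with $\theta_i$ smooth and $\varphi_i$ bounded, is positive.

These products converge weakly when the bounded quasi-psh functions involved are approximated by decreasing sequences of $K\omega$-psh functions, with $K$ fixed. This remains true after multiplication by a continuous function of $\varphi_0$. Smooth approximations of this kind exist globally [BK], so we may integrate by parts.

**(F2) Convergence in capacity** [BT1]. Suppose $\varphi_j\downarrow\varphi$, and that $\varphi_j,\psi_{1,j},\dots,\psi_{n,j}$ are uniformly bounded and $K\omega$-psh. Then
$$\int_X(\varphi_j-\varphi)\bigwedge_{i=1}^n(K\omega+dd^c\psi_{i,j})\to0.$$

**(F3) Maximum principle.** If $\varphi\le\psi$ are bounded and $\theta$-psh on an open set, then $\theta_\varphi^n\le\theta_\psi^n$ on $\{\varphi=\psi\}$.

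Indeed, plurifine locality [BT2] gives $\theta^n_{\max(\psi,\varphi+\varepsilon)}\ge\mathbf 1_{\{\varphi=\psi\}}\theta_\varphi^n$, and we let $\varepsilon\downarrow0$.

**(F4) Mixed inequality.** Let $\sigma$ be a positive measure not charging pluripolar sets. Suppose $T_i=\theta_i+dd^c\varphi_i\ge0$ on an open set, with $\varphi_i$ bounded and $T_i^n\ge F_i\sigma$, $F_i\geq 0$. Then
$$T_1\wedge\dots\wedge T_n\ge(F_1\cdots F_n)^{1/n}\sigma.$$
In particular, for $0\le r\le1$,
$$\big((1-r)T_1+rT_2\big)^n\ge\big((1-r)F_1^{1/n}+rF_2^{1/n}\big)^n\sigma.$$

For $\theta_i=0$ this is Dinew's theorem [D1]. In general, on small coordinate balls choose quadratic polynomials $q_i$ with $\theta_i\le dd^cq_i\le\theta_i+\varepsilon\omega$. Dinew's theorem for $q_i+\varphi_i$ gives $\bigwedge_i(T_i+\varepsilon\omega)\ge(F_1\cdots F_n)^{1/n}\sigma$. Now let $\varepsilon\to0$.

**(F5) Envelopes** [GL2, Theorem 2.3]. Let $\Omega$ be a Hermitian metric and $h\in\mathcal D$. There is a largest $\Omega$-psh function $\eta\le h$. It is bounded, and $\Omega_\eta^n$ is carried by $\{\eta=h\}$.

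**(F6) A lower bound for densities.** For $p>1$ there is $m_p=m_p(\omega)>0$ with the following property. If $\eta$ is bounded and $\omega$-psh, and $\omega_\eta^n\le F\omega^n$ with $F\in L^p$, then $\int_XF^p\omega^n\ge m_p$.

This combines two results from [GL3, §§1.2, 2.1]. First, there is a uniform $c>0$ such that every $F_0\ge0$ with $\|F_0\|_p\le1$ admits a bounded $\omega$-psh $\psi$ with $\omega_\psi^n\ge cF_0\omega^n$. Second, $\omega_\eta^n\le t\,\omega_\psi^n$ forces $t\ge1$.

**(F7) Monotonicity** [GL2, Proposition 3.2]. If $\omega'\le\omega$ are Hermitian metrics, then $\mathrm{Vol}_-(\omega')\le\mathrm{Vol}_-(\omega)$.

## 3. The contact lemma

Fix $\theta,\rho,\omega$ as in (2). In this section $u,v$ are bounded $\theta$-psh functions with
$$\mu:=\theta_u^n\le\theta_v^n,\qquad w:=u-v,\qquad\inf_Xw=0. \tag{4}$$
Every set $\{w<\delta\}$ with $\delta>0$ has positive volume, since otherwise $w\ge\delta$ everywhere.

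**Lemma 1.** *Given $\delta>0$ and $K\ge1$, there is a constant $M$ with the following property. Let $\Omega$ be a Hermitian metric and $U\subset X$ an open set. Let $\chi,q\in C^\infty(X)$ satisfy $|\chi|,|q|\le K$ and*
$$\Omega\le K\omega+dd^c\chi\ \text{ on }X,\qquad\Omega\le\omega+dd^cq\ \text{ on }U.$$
*Then there is an $\Omega$-psh function $\eta$ with $|\eta|\le M$ such that $\Omega_\eta^n$ is carried by $\{w<\delta\}$ and $\Omega_\eta^n\le\mu$ on $U$.*

*Proof.* For $r\in(0,1)$, to be chosen below, put
$$h=v+\frac wr-q-\max\Big(\rho,-\frac\delta r\Big)\in\mathcal D.$$
Let $\eta$ be the largest $\Omega$-psh function below $h$. By (F5), $\Omega_\eta^n$ is carried by $D=\{\eta=h\}$.

*Bounds for $\eta$.* Put $K_1=K+\sup|v|$. Then $h\ge-K_1$, so $\eta\ge-K_1$.

The function $\eta+\chi$ is $K\omega$-psh. By $L^1$-compactness of sup-normalized $K\omega$-psh functions,
$$\int_X(\sup\eta-\eta)\,\omega^n\le C(K,\omega).$$
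On $Y=\{w<\delta/2\}$ we have $\eta\le K_1+\frac\delta{2r}+|\rho|$. Averaging over $Y$ gives
$$\sup_X\eta\le\frac\delta{2r}+K_2,\qquad K_2=K_1+\frac{C(K,\omega)+\int_X|\rho|\,\omega^n}{\int_Y\omega^n}.$$
The constants $K_1,K_2$ do not depend on $r,\Omega,U,\chi,q$. Fix $r$ so small that $K_1+K_2<\frac\delta{2r}$. Then $|\eta|\le M:=\delta/r$.

*Location of $D$.* On $D$,
$$\frac wr-\max\Big(\rho,-\frac\delta r\Big)=\eta-v+q\le\frac\delta{2r}+K_2+K_1<\frac\delta r.$$
Both $w/r$ and $-\max(\rho,-\delta/r)$ are nonnegative. Hence
$$D\subset\{w<\delta\}\cap\{\rho>-\delta/r\}.$$

*Comparison with $\mu$.* The open set $U'=U\cap\{\rho>-\delta/r\}$ contains $D\cap U$. On $U'$ the function $\psi=\eta+q+\rho$ is bounded, and
$$\theta_\psi\ge\omega+dd^cq+dd^c\eta\ge\Omega_\eta\ge0.$$
Thus $\psi$ is $\theta$-psh on $U'$ and $\theta_\psi^n\ge\Omega_\eta^n$ there. On $U'$ the inequality $\eta\le h$ reads
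$$\varphi:=(1-r)v+r\psi\le u,$$
with equality on $D\cap U$.

Put $\sigma=\mu+\Omega_\eta^n$, and write $\mu=F_1\sigma$ and $\Omega_\eta^n=F_2\sigma$. By (F3), (F4) and (4), on $D\cap U$ we have
$$F_1\sigma=\theta_u^n\ge\theta_\varphi^n\ge\big((1-r)F_1^{1/n}+rF_2^{1/n}\big)^n\sigma.$$
So $F_2\le F_1$ holds $\sigma$-a.e. on $D\cap U$. Since $\Omega_\eta^n$ vanishes outside $D$, the lemma follows. ∎

**Lemma 2.** *Under (4), the set $E=\{w=0\}$ satisfies $\mu(E)\ge\mathrm{Vol}_-(\omega)$. If $\mu=f\omega^n$ with $f\in L^p$, $p>1$, then $\int_Ef^p\omega^n\ge m_p$.*

*Proof.* Apply Lemma 1 with $\Omega=\omega$, $U=X$ and $\chi=q=0$. For each $\delta>0$ we obtain a bounded $\omega$-psh function $\eta$ with $\omega_\eta^n\le\mathbf 1_{\{w<\delta\}}\mu$. Hence $\mu(\{w<\delta\})\ge\mathrm{Vol}_-(\omega)$. In the $L^p$ case, (F6) gives $\int_{\{w<\delta\}}f^p\omega^n\ge m_p$. Let $\delta\downarrow0$. ∎

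## 4. Surfaces: proof of Theorem A

Let $n=2$ and $\mu=\theta_u^2=\theta_v^2$. Normalize $w=u-v$ by $\inf w=0$.

We will add a large multiple of $dw\wedge d^cw$ to a Gauduchon metric. Modulo $dd^c$-exact forms, this hardly changes the metric where $w$ is small. Lemma 1 therefore produces a Monge–Ampère measure of mass at most $\mu(X)$. But the enlarged metric is $dd^c$-closed, so all its Monge–Ampère measures have the same mass, which is large unless $dw=0$. Since $w$ is not smooth, we carry this out on approximations.

**Step 1: $(dd^cw)^2=0$.** By (F4), $\theta_u\wedge\theta_v\ge\mu$. Therefore
$$(dd^cw)^2=\theta_u^2-2\theta_u\wedge\theta_v+\theta_v^2\le0.$$
This measure has total mass zero by Stokes' theorem, so it vanishes.

**Step 2: enlarged metrics.** By Gauduchon's theorem [Ga] there is a Hermitian metric $\omega_0$ with $dd^c\omega_0=0$. Scale it so that $\omega_0\le\omega/2$.

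Choose $L\ge1$ and smooth $L\omega$-psh functions $u_j\downarrow u$, $v_j\downarrow v$ with $|u_j|,|v_j|\le L$. Put $w_j=u_j-v_j$ and
$$\Gamma_j=dw_j\wedge d^cw_j=dd^c(w_j^2/2)-w_j\,dd^cw_j. \tag{5}$$
Then $\Gamma_j\ge0$, $\Gamma_j^2=0$ and $dd^c\Gamma_j=-(dd^cw_j)^2$.

Fix $A>0$ and set
$$\Omega_j=\omega_0+A\Gamma_j,\qquad\delta=\frac1{8AL},\qquad K=1+8AL^2,\qquad U_j=\{|w_j|<2\delta\},$$
$$\chi_j=A\big((u_j+L)^2+(v_j+L)^2\big),\qquad q_j=A\big(w_j^2/2+2\delta(u_j+v_j)\big).$$
Then $|\chi_j|,|q_j|\le K$. We check the other two hypotheses of Lemma 1.

First, $dd^c(u_j+L)^2\ge2\,du_j\wedge d^cu_j-4L^2\omega$, and likewise for $v_j$. Also $\Gamma_j\le2\,du_j\wedge d^cu_j+2\,dv_j\wedge d^cv_j$. Hence
$$\Omega_j\le K\omega+dd^c\chi_j\quad\text{on }X. \tag{6}$$

Second, $\pm dd^cw_j\le2L\omega+dd^c(u_j+v_j)$. By (5), on $U_j$ we get
$$\Omega_j\le\omega_0+4A\delta L\,\omega+dd^cq_j\le\omega+dd^cq_j.$$

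Let $\eta_j$ be the functions given by Lemma 1. They are bounded uniformly in $j$. By (6), both $\chi_j$ and $\eta_j+\chi_j$ are $K\omega$-psh. Put
$$I_j=\int_X(\Omega_j+dd^c\eta_j)^2.$$

**Step 3: an upper bound for $I_j$.** By Lemma 1, the set $U_j$ contributes at most $\mu(X)$ to $I_j$. The remaining mass lies in $\{w<\delta\}\setminus U_j$, where $|w_j-w|\ge\delta$. By (6) and (F2),
$$I_j\le\mu(X)+\frac1\delta\int_X|w_j-w|\,\big(K\omega+dd^c(\eta_j+\chi_j)\big)^2=\mu(X)+o(1). \tag{7}$$

**Step 4: computing $I_j$.** Integration by parts gives
$$I_j=\int_X\Omega_j^2+2\int_X\eta_j\,dd^c\Omega_j=\int_X\omega_0^2+2A\int_X\Gamma_j\wedge\omega_0-2A\int_X\eta_j\,(dd^cw_j)^2. \tag{8}$$
By Step 1 and another integration by parts,
$$\begin{aligned}\int_X\eta_j(dd^cw_j)^2&=\int_X\eta_j\,dd^c(w_j-w)\wedge dd^c(w_j+w)\\&=\int_X(w_j-w)\,dd^c\eta_j\wedge dd^c(w_j+w).\end{aligned}$$
Both $\eta_j=(\eta_j+\chi_j)-\chi_j$ and $w_j+w$ are differences of uniformly bounded $K'\omega$-psh functions, with $K'$ independent of $j$. So the last integral tends to zero by (F2).

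Comparing (7) and (8), we obtain
$$\limsup_{j\to\infty}\int_Xdw_j\wedge d^cw_j\wedge\omega_0\le\frac{\mu(X)}{2A}.$$
The sequence $w_j$ does not depend on $A$, and $A$ is arbitrary. Thus $dw_j\to0$ in $L^2$. Since $w_j\to w$ in $L^1$, the function $w$ is constant almost everywhere, and hence everywhere. ∎

## 5. Non-uniqueness: proof of Theorems B and D(3)

### 5.1. Reduction to an ordinary differential equation

We use a Calabi-type ansatz. Since $n\ge3$, we can write $n=a+b+1$ with integers $a,b\ge1$. Write points of $\mathbb P^n$ as $[z:\zeta]$, with $z\in\mathbb C^{a+1}$ and $\zeta\in\mathbb C^{b+1}$. The function
$$x=\frac{|z|^2}{|z|^2+|\zeta|^2}:\mathbb P^n\to[0,1]$$
is real-analytic, and it is a submersion on the dense open set $\{0<x<1\}$. On that set put $s=\log(|z|^2/|\zeta|^2)$ and
$$\alpha=dd^c\log|z|^2,\qquad\beta=dd^c\log|\zeta|^2,\qquad\gamma=x(1-x)\,ds\wedge d^cs.$$
These forms are semipositive, and $\alpha^{a+1}=\beta^{b+1}=\gamma^2=0$. We have $dd^cs=\alpha-\beta$ and $dx=x(1-x)\,ds$. Therefore
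$$\omega_{FS}=\beta+dd^c\log(1+e^s)=x\alpha+(1-x)\beta+\gamma.$$

Let $\lambda$ be a polynomial that is positive on $[0,1]$, and put $\kappa=x(1-x)\lambda$. Define the real-analytic Hermitian metric
$$\omega=\omega_{FS}+\lambda(x)\,dx\wedge d^cx=\omega_{FS}+\kappa\gamma.$$

For $y\in C^\infty([0,1])$ with $y(0)=0$ and $y(1)=1$, the function
$$u_y=\int_0^x\frac{y(t)-t}{t(1-t)}\,dt$$
is smooth on $\mathbb P^n$. Since $du_y/ds=y-x$, we have $dd^cu_y=(y-x)(\alpha-\beta)+(y'-1)\gamma$. Hence
$$\omega+dd^cu_y=y\alpha+(1-y)\beta+(y'+\kappa)\gamma.$$
So $u_y$ is $\omega$-psh whenever $0\le y\le1$ and $y'+\kappa\ge0$. With $P(t)=t^a(1-t)^b$,
$$(\omega+dd^cu_y)^n=\frac{P(y)\,(y'+\kappa)}{P(x)}\,\omega_{FS}^n. \tag{9}$$

### 5.2. The data

Fix $N\ge2$ and let
$$y_0(x)=\tfrac12\big(1+T_{2N-1}(2x-1)\big),$$
where $T_{2N-1}$ is the Chebyshev polynomial. Then $y_0(0)=0$, $y_0(1)=1$, and $y_0'>0$ at both endpoints. The $2N-2$ critical points of $y_0$ are nondegenerate. They divide $[0,1]$ into $N$ intervals on which $y_0$ increases from $0$ to $1$, and $N-1$ intervals on which it decreases from $1$ to $0$.

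Choose $\lambda$ so that
$$k:=y_0'+\kappa>0\quad\text{on }[0,1].$$
Any large constant will do. Put
$$\mu=(\omega+dd^cu_{y_0})^n=\Big(\frac{y_0}x\Big)^a\Big(\frac{1-y_0}{1-x}\Big)^bk\;\omega_{FS}^n.$$
The coefficient is a polynomial in $x$. It is nonnegative on $[0,1]$ and vanishes there exactly at the critical points of $y_0$.

For $N=2$ we have
$$y_0=x(3-4x)^2,\qquad1-y_0=(1-x)(1-4x)^2,\qquad y_0'=9-48x(1-x).$$
Taking $\lambda=48$ and $a=b=1$ gives $k=9$ and equation (3), with solution $u_{y_0}=8x(1-x)$.

### 5.3. A free parameter on each decreasing interval

Put $Z=y_0(1-y_0)$. We look for solutions $y=y_0+ZR$ with $|R|<1$. Then
$$y=y_0\big(1+(1-y_0)R\big),\qquad1-y=(1-y_0)(1-y_0R).$$
So $0\le y\le1$ and $P(y)=P(y_0)/Q(x,R)$, where
$$Q(x,R)=\big(1+(1-y_0)R\big)^{-a}(1-y_0R)^{-b}>0.$$
By (9), $u_y$ is an $\omega$-psh solution with measure $\mu$ provided that $y'+\kappa=kQ$. This condition is $(ZR)'=k(Q-1)$, or equivalently
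$$ZR'=R\,H(x,R),\qquad H(x,R)=k\,\frac{Q(x,R)-1}R-Z'. \tag{10}$$
Since $Q(x,0)=1$, the function $H$ is smooth on $[0,1]\times(-1,1)$. Moreover
$$H(x,0)=k\big(by_0-a(1-y_0)\big)-Z'.$$

**Lemma 3.** *Let $[c,d]$ be an interval on which $y_0$ decreases from $1$ to $0$. For all small $|\tau|$, equation (10) has a solution $R_\tau\in C^\infty([0,1])$ that is supported in $[c,d]$, satisfies $|R_\tau|<1$, and equals $\tau$ at the midpoint. It depends pointwise continuously on $\tau$.*

*Proof.* The function $Z$ is positive on $(c,d)$ and has double zeros at $c$ and $d$. Hence
$$H(c,0)=b\,k(c)>0,\qquad H(d,0)=-a\,k(d)<0.$$
This is where we use both $a\ge1$ and $b\ge1$. Choose a small $\varepsilon\in(0,1)$ such that
$$H\ge\varepsilon\ \text{ on }[c,c+\varepsilon]\times[-\varepsilon,\varepsilon],\qquad H\le-\varepsilon\ \text{ on }[d-\varepsilon,d]\times[-\varepsilon,\varepsilon].$$

Equation (10) is regular on $(c,d)$ and has the solution $R=0$. So for small $|\tau|$, the solution with value $\tau$ at the midpoint exists on $[c+\varepsilon,d-\varepsilon]$ and satisfies $|R|<\varepsilon$ there. If $\tau\ne0$, it never vanishes, by uniqueness for regular equations.

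Continue this solution to the left. As long as $|R|\le\varepsilon$, on $(c,c+\varepsilon]$ we have
$$(\log|R|)'=\frac HZ\ge\frac{\varepsilon'}{(x-c)^2}$$
for some $\varepsilon'>0$. Thus $|R|$ decreases as $x$ decreases. The solution therefore extends to all of $(c,c+\varepsilon]$, and
$$|R(x)|\le Ce^{-\varepsilon'/(x-c)}.$$

Differentiating (10) gives, by induction, $R^{(m)}=R\,H_m(x,R)/Z^m$ with $H_m$ smooth on $[0,1]\times(-1,1)$. Hence every derivative of $R$ tends to $0$ as $x\downarrow c$. The same argument applies as $x\uparrow d$.

The extension of $R$ by zero is therefore smooth and solves (10) on $[0,1]$. Continuity in $\tau$ is continuous dependence on initial data. ∎

Apply Lemma 3 independently on each of the $N-1$ decreasing intervals. For $\tau$ in a cube $[-\tau_0,\tau_0]^{N-1}$ we obtain distinct functions $y_\tau$. They give smooth $\omega$-psh solutions $u_\tau=u_{y_\tau}$ of $\omega_u^n=\mu$. Since $du_\tau/ds=y_\tau-x$, no two of these differ by a constant. Taking $N=2$ proves Theorem B on $\mathbb P^n$.

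### 5.4. Projective manifolds

Let $X$ be projective of dimension $n\ge3$. A generic linear projection gives a finite surjective map $\pi:X\to\mathbb P^n$ with $\pi^*\mathcal O(1)$ ample. Choose $h\in C^\infty(X)$ with $\pi^*\omega_{FS}+dd^ch>0$. Since $\omega\ge\omega_{FS}$, the form $\omega_X=\pi^*\omega+dd^ch$ is a Hermitian metric.

The functions $u_\tau\circ\pi-h$ are smooth and $\omega_X$-psh, and no two differ by a constant. They all have Monge–Ampère form $\pi^*\mu$. This form is smooth, and it is positive almost everywhere because $\pi$ is a local biholomorphism outside a proper analytic subset. This proves Theorem B. ∎

### 5.5. Proof of Theorem D(3)

The map $(t,\tau)\mapsto t+u_\tau$ from $[0,1]\times[-\tau_0,\tau_0]^{N-1}$ to $\mathcal S$ is injective. It is continuous in the sup norm by dominated convergence. So its image is a topological $N$-cube.

Let $V_0=\int\omega_{FS}^n$. By (F7), $\mathrm{Vol}_-(\omega)\ge V_0$. The push-forward of $\omega_{FS}^n/V_0$ under $x$ is the beta distribution $P(x)\,dx/\int_0^1P$. Therefore
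$$\mu(\mathbb P^n)=V_0\,\frac{\int_0^1P(y_0)\,k\,dx}{\int_0^1P(x)\,dx}.$$

The function $\lambda_0=\max(-y_0',0)/(x(1-x))$ is continuous on $[0,1]$, since it vanishes near the endpoints. Take polynomials $\lambda>\lambda_0$ converging uniformly to $\lambda_0$. Then $k>0$, and $k\to\max(y_0',0)$ uniformly. In the limit, each of the $N$ increasing intervals contributes $\int_0^1P$ to the numerator. So $\mu(\mathbb P^n)\to NV_0$, which proves the claim. ∎

## 6. Proof of Theorem C

Let $u,v$ be two bounded solutions, normalized so that $w=u-v$ has infimum $0$. Put $E=\{w=0\}$. By Lemma 2, $\int_Ef^p\omega^n>0$, so $E\cap G$ has positive volume. We will show that $\mathbf 1_E$ is constant almost everywhere on $G$.

**Step 1: an energy bound.** Let $T=\sum_{k=0}^{n-1}\theta_u^k\wedge\theta_v^{n-1-k}$. Then
$$dd^cw\wedge T=\theta_u^n-\theta_v^n=0.$$
The current $T$ is a sum of terms $\beta\wedge(dd^cu)^k\wedge(dd^cv)^l$ with $\beta$ smooth. Hence $dd^cT$ is a finite signed measure; let $C_0$ be its total variation.

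For $t>0$ we have
$$t^2\int_Xe^{-tw}\,dw\wedge d^cw\wedge T=t\int_Xe^{-tw}\,dd^cw\wedge T+\int_Xe^{-tw}\,dd^cT\le C_0. \tag{11}$$
The identity is Stokes' theorem when $u,v$ are smooth, and it extends to bounded $u,v$ by (F1). The inequality uses $dd^cw\wedge T=0$ and $w\ge0$.

**Step 2: absolutely continuous parts.** Let $B\ge0$ be the absolutely continuous part of $\theta_u$. It is a $(1,1)$-form with $L^1$ coefficients.

We claim that $B^n\ge f\omega^n$ pointwise almost everywhere. In a chart, let $\beta>0$ be a constant $(1,1)$-form. By (F4), after taking absolutely continuous parts,
$$B\wedge\beta^{n-1}\ge f^{1/n}(\beta^n/\omega^n)^{1-1/n}\,\omega^n\quad\text{a.e.}$$
Using a countable dense set of forms, we see that at almost every point this holds for all $\beta>0$. At such a point take $\beta=B+\varepsilon\omega$. Since $B\wedge\beta^{n-1}\le\beta^n$, we get $\beta^n\ge f\omega^n$. Letting $\varepsilon\to0$ proves the claim.

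Next, as measures,
$$dw\wedge d^cw\wedge T\ge dw\wedge d^cw\wedge B^{n-1}, \tag{12}$$
where the right side is the pointwise product. To see this, mollify $u$ and $v$ in a chart. For a suitable $C$, the forms $\theta+C\varepsilon\omega+dd^cu_\varepsilon$ and $\theta+C\varepsilon\omega+dd^cv_\varepsilon$ are semipositive. Let $T_\varepsilon$ be the analogue of $T$ built from them. Then
$$dw_\varepsilon\wedge d^cw_\varepsilon\wedge T_\varepsilon\ge dw_\varepsilon\wedge d^cw_\varepsilon\wedge(\theta+C\varepsilon\omega+dd^cu_\varepsilon)^{n-1}\ge0.$$
The left side converges weakly to the left side of (12), by (F1). The middle term converges almost everywhere to the right side of (12). Fatou's lemma gives (12).

Almost everywhere on $G$ we have $f>0$, and hence $B>0$. Diagonalizing $B$ with respect to $\omega$ gives
$$dw\wedge d^cw\wedge B^{n-1}\ge\lambda\;dw\wedge d^cw\wedge\omega^{n-1},\qquad\lambda:=\frac f{\operatorname{tr}_\omega B}.$$
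Put $\psi_t=e^{-tw/2}$. By (11) and (12),
$$\sup_{t>0}\int_G\lambda\,|\nabla\psi_t|^2\,\omega^n<\infty. \tag{13}$$

**Step 3: restriction to lines.** Take a cube in real coordinates, relatively compact in $G$, and fix a coordinate direction. Almost every segment $\ell$ crossing the cube in that direction has the following properties.

* The restrictions of $g$ and $w$ to $\ell$ have absolutely continuous representatives, and $f\ge e^g$ a.e. on $\ell$.
* $\int_\ell\operatorname{tr}_\omega B<\infty$.
* $\liminf_{t\to\infty,\ t\in\mathbb N}\int_\ell\lambda|\psi_t'|^2<\infty$.

The last property follows from (13) by Fubini's theorem and Fatou's lemma.

On such a segment $g$ is bounded, so $\int_\ell\lambda^{-1}<\infty$. Use the continuous representative of $w|_\ell$. Along a suitable sequence $t\to\infty$, the Cauchy–Schwarz inequality gives
$$|\psi_t(s_2)-\psi_t(s_1)|^2\le C_\ell\int_{s_1}^{s_2}\lambda^{-1}\qquad(s_1<s_2\text{ in }\ell).$$
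So the pointwise limit $\mathbf 1_{\{w=0\}}$ of $\psi_t$ is continuous on $\ell$, and therefore constant on $\ell$.

It follows that all distributional first derivatives of $\mathbf 1_E$ vanish in $G$. Since $G$ is connected and $E\cap G$ has positive volume, $u-v=\inf_X(u-v)$ almost everywhere on $G$. Exchanging $u$ and $v$ gives $u-v=\sup_X(u-v)$ almost everywhere on $G$. Hence $u-v$ is constant. ∎

## 7. Proof of Theorem D(1) and D(2)

Take $\theta=\omega$ and $\rho=0$ in Section 3.

**Proof of (2).** Let $u,v$ be bounded solutions with $u-v$ nonconstant. The sets where $u-v$ equals its infimum and its supremum are disjoint. By Lemma 2, each has $\mu$-measure at least $\mathrm{Vol}_-(\omega)$. Thus $\mu(X)\ge2\,\mathrm{Vol}_-(\omega)$.

Now suppose $\omega'\le\omega\le\Lambda\omega'$ with $\omega'$ Kähler. If a bounded solution $u$ exists, then by (F7)
$$\mu(X)\le\int_X(\Lambda\omega'+dd^cu)^n=\Lambda^n\int_X\omega'^n\le\Lambda^n\,\mathrm{Vol}_-(\omega).$$
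This proves the last assertion of (2). ∎

**Proof of (1).** The statement is analogous to the spectral theorem for convex monotone maps in ergodic control [AG]. Let $(\nu,m)$ be $(\mu,\mathrm{Vol}_-(\omega))$ in the first case, and $(f^p\omega^n,m_p)$ in the second. Put $N=\lfloor\nu(X)/m\rfloor$. Let $(u_k)$ be a sequence that is dense in $\mathcal S\subset C(X)$.

Fix $J$. Call two points of $X$ equivalent if each function $u_k-u_l$, $k,l\le J$, takes the same value at both. The equivalence classes are closed. Call a class *heavy* if its $\nu$-measure is at least $m$. There are at most $N$ heavy classes, so we can choose points $\xi_1^J,\dots,\xi_N^J$ that meet all of them.

Fix $l\le J$ and put $\Phi=(u_k-u_l)_{k\le J}:X\to\mathbb R^J$. The fibres of $\Phi$ are the equivalence classes. The convex function
$$S(t)=\max_X\langle t,\Phi\rangle$$
is differentiable at almost every $t\in(0,\infty)^J$. At such $t$, every maximizer $\xi$ satisfies $\Phi(\xi)=\nabla S(t)$. So the maximizers form a single class.

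This class is the set where $u_l-v$ is minimal, for $v=\sum_kt_ku_k/\sum_kt_k$. By (F4), $\omega_v^n\ge\mu$. Lemma 2 then shows that the class is heavy. Consequently
$$S(t)=\max_i\langle t,\Phi(\xi_i^J)\rangle$$
for almost every $t\in(0,\infty)^J$, and by continuity for all $t\in[0,\infty)^J$. Taking $t$ to be a coordinate vector gives
$$\max_X(u_k-u_l)=\max_i\,(u_k-u_l)(\xi_i^J)\qquad(k,l\le J).$$

Let $J\to\infty$ along a subsequence on which each $\xi_i^J$ converges to a point $\xi_i$. By continuity and density, $\max_X(u-v)=\max_i(u-v)(\xi_i)$ for all $u,v\in\mathcal S$. Applying this also to $v-u$ proves (1). ∎

## References

[AG] M. Akian, S. Gaubert, *Spectral theorem for convex monotone homogeneous maps, and ergodic control*, Nonlinear Anal. 52 (2003).

[BLZ] P. Badiane, C. H. Lu, A. Zeriahi, *Complex Monge–Ampère equations on Hermitian manifolds: from bounded to smooth solutions*, arXiv:2610.06473.

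[BT1] E. Bedford, B. A. Taylor, *A new capacity for plurisubharmonic functions*, Acta Math. 149 (1982).

[BT2] E. Bedford, B. A. Taylor, *Fine topology, Šilov boundary, and $(dd^c)^n$*, J. Funct. Anal. 72 (1987).

[Bł] Z. Błocki, *Uniqueness and stability for the complex Monge–Ampère equation on compact Kähler manifolds*, Indiana Univ. Math. J. 52 (2003).

[BK] Z. Błocki, S. Kołodziej, *On regularization of plurisubharmonic functions on manifolds*, Proc. Amer. Math. Soc. 135 (2007).

[CX] J. Cheng, Y. Xu, *Viscosity solution to complex Hessian equations on compact Hermitian manifolds*, arXiv, June 2024.

[DZZ] Q.-T. Dang, L. Zhang, B. Zhou, *Uniform estimates for complex Monge–Ampère equations II: Hermitian manifolds*, arXiv:2610.39259.

[D1] S. Dinew, *An inequality for mixed Monge–Ampère measures*, Math. Z. 262 (2009).

[D2] S. Dinew, *Uniqueness in $\mathcal E(X,\omega)$*, J. Funct. Anal. 256 (2009).

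[Ga] P. Gauduchon, *Le théorème de l'excentricité nulle*, C. R. Acad. Sci. Paris 285 (1977).

[GL2] V. Guedj, C. H. Lu, *Quasi-plurisubharmonic envelopes 2: Bounds on Monge–Ampère volumes*, Algebr. Geom. 9 (2022).

[GL3] V. Guedj, C. H. Lu, *Quasi-plurisubharmonic envelopes 3: Solving Monge–Ampère equations on hermitian manifolds*, J. Reine Angew. Math. 800 (2023); arXiv:2107.01938.

[GZ] V. Guedj, A. Zeriahi, *Degenerate Complex Monge–Ampère Equations*, EMS Tracts in Mathematics 26, 2017.

[KN1] S. Kołodziej, N. C. Nguyen, *Weak solutions to the complex Monge–Ampère equation on Hermitian manifolds*, Contemp. Math. 644 (2015); arXiv:1312.5491.

[KN2] S. Kołodziej, N. C. Nguyen, *Stability and regularity of solutions of the Monge–Ampère equation on Hermitian manifolds*, Adv. Math. 346 (2019); arXiv:1501.05749.

[LPT] C. H. Lu, T.-T. Phung, T.-D. Tô, *Stability and Hölder regularity of solutions to complex Monge–Ampère equations on compact Hermitian manifolds*, Ann. Inst. Fourier 71 (2021); arXiv:2003.08417.

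[Ng] N. C. Nguyen, *The complex Monge–Ampère type equation on compact Hermitian manifolds and applications*, Adv. Math. 286 (2016).

[TW] V. Tosatti, B. Weinkove, *The complex Monge–Ampère equation on compact Hermitian manifolds*, J. Amer. Math. Soc. 23 (2010).
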